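\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\Ab}{\mathbf{Ab}}
\newcommand{\mal}{\mathbin{\text{\textcircled{\scriptsize m}}}}
\newcommand{\bp}{\mathbin{\square}}
\newcommand{\bb}{\mathbin{**}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }

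\title{Separating Regular Languages with\\ Nested Modular and Group Quantifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-order logic on finite words can be extended with quantifiers that count modulo an integer or, more generally, that compute a product in a finite group. Bounding the nesting depth of these quantifiers gives infinite hierarchies whose bottom level is first-order logic. We prove that separation of regular languages is decidable at every level, for arbitrary moduli, for each fixed modulus, and for arbitrary groups. Hence one can compute the least depth needed to define a regular language. One can also compute the least number of groups in an iterated block product decomposition of a finite semigroup.

These results follow from a stronger one. For every level, and every monadic second-order property of graphs that is closed under inverse homomorphisms, one can decide whether some semigroup of that level has a two-sided Cayley graph with that property. Unlike separation, this problem lends itself to an induction on the level.
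\end{abstract}

\section{Introduction}

The \emph{separation problem} for a logic takes two regular languages as input. It asks for a sentence that is true on the first and false on the second. Taking the second language to be the complement of the first gives the \emph{membership problem}. For first-order logic, membership was settled by Sch\"utzenberger, McNaughton and Papert~\cite{Sch65,MP71}. Separation follows from Henckell's computation of aperiodic pointlike sets~\cite{Hen88}, as Almeida observed~\cite{Alm99}. Place and Zeitoun~\cite{PZ16} gave an elementary proof, which is our starting point.

A main reason for studying separation is that it helps with the classes built on top of a logic. Henckell's work, in particular, belongs to the effort to measure how many layers of groups must be added to aperiodic semigroups in order to reach a given semigroup. Such arguments usually climb a single step: separation for one class gives membership for the next, and the induction stops there. In this paper we climb all the steps of the hierarchies that counting quantifiers build above first-order logic.

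\head{Modular and group quantifiers.}
A \emph{modular quantifier} tests the number of positions that satisfy a formula, modulo an integer. Straubing, Th\'erien and Thomas~\cite{STT95} proved that first-order logic with these quantifiers defines exactly the regular languages whose syntactic semigroup contains only solvable groups. A \emph{group quantifier} tests a product in an arbitrary finite group. With these, all regular languages become definable~\cite{BIS90}. In both logics, \emph{level $n$} consists of the formulas in which the new quantifiers are nested at most $n$ deep. First-order quantifiers may be used freely anywhere.

For group quantifiers, the least level has an algebraic meaning. The Krohn--Rhodes complexity of a semigroup is the least number of groups in a wreath product decomposition into groups and aperiodic semigroups~\cite{KR68}. Replacing the wreath product by its two-sided version, the block product of Rhodes and Tilson~\cite{RT89}, gives exactly the nesting depth of group quantifiers.

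\head{Contributions and main ideas.}
We prove that separation is decidable, and that pointlike sets are computable, at every level of these hierarchies. The moduli may be arbitrary or fixed. It follows that the least level of a regular language is computable.

The difficulty is that a quantifier of level $n+1$ may count the positions satisfying any property of level $n$. There are infinitely many such properties, and we must know how they can be combined. We therefore solve a more general problem. Finitely many properties of positions describe each word as a path in a finite graph. We ask whether level $n$ can do so in a graph that satisfies a given monadic second-order sentence, assumed to be closed under inverse homomorphisms. There are three ingredients.
\begin{itemize}[leftmargin=*]
\item First-order logic can always refine the graph into one made of nested cycles. Such graphs have finitely many monadic second-order types. At level $0$, the problem is then solved by a saturation procedure on sets of types.
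\item Whether one layer of group quantifiers, followed by first-order logic, can succeed above a given graph is again a monadic second-order property of that graph. This reduces level $n+1$ to level $n$. The same works for a fixed modulus.
\item For arbitrary moduli, we show that a first-order refinement of the graph makes one computable modulus sufficient.
\end{itemize}

\head{Related work.}
Separation is known to be decidable at both ends of the modular hierarchy: at level $0$, as recalled above, and for the whole logic, by a theorem of van Gool and Steinberg~\cite{vGS19} that extends~\cite{HRS10}. Place and Zeitoun~\cite{PZsf} solved separation for star-free closures of classes of group languages. These cover the part of level $1$ in which a counting quantifier only reads the letters of an interval. We know of no earlier algorithm for a full level above $0$, even for membership.

Margolis, Rhodes and Schilling~\cite{MRS24} have announced that the one-sided Krohn--Rhodes complexity is decidable. We do not use this result. Rhodes and Steinberg~\cite[Chapter~5]{RS09} study a ``two-sided complexity'' in which consecutive layers of groups count as one. It is a lower bound for our measure, but a different invariant (Example~\ref{ex:main}).

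Besides standard semigroup theory and the logical characterizations above, we use two published theorems: Courcelle's theorem~\cite{Cou90} and Ash's theorem~\cite{Ash91}, the latter in the form given in~\cite{PZgr}. We also borrow several ideas. The induction in Lemma~\ref{lem:onesort} is that of Wilke~\cite{Wil99}, as adapted to separation in~\cite{PZ16}, and its output resembles Simon's factorization forests~\cite{Sim90}. The lists in Lemma~\ref{lem:lists} are a form of the Rhodes expansion~\cite{RS09}. The descent in the $\cJ$-order in Section~\ref{sec:moduli} is familiar from work on limitedness~\cite{Sim94}.

\head{Paper outline.}
Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:logic} defines the hierarchies and states the main theorem. Section~\ref{sec:algo} presents the general problem and the algorithm, whose soundness and completeness are proved in Sections~\ref{sec:sound} and~\ref{sec:complete}. Section~\ref{sec:define} shows that the reduction stays within monadic second-order logic. Section~\ref{sec:moduli} bounds the moduli.

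\section{Preliminaries}\label{sec:prelim}

\head{Words and semigroups.}
We fix a finite alphabet $A$. Languages are subsets of $A^+$. The $i$-th letter of $w$ is $w_i$, and $w_{<i}$, $w_{>i}$ are the prefix and suffix around it. All semigroups other than $A^+$ are finite. We write $S^1$ for $S$ with a \emph{new} identity $1$, which is the image of the empty word. As usual, $\omega\geq1$ is an integer such that $s^\omega$ is idempotent for all $s\in S$. An element $s$ is \emph{aperiodic} if $s^\omega=s^{\omega+1}$, and a semigroup is aperiodic if all its elements are. The set $2^S$ is a semigroup under the elementwise product.

A \emph{pseudovariety} is a class of finite semigroups closed under finite direct products and division, that is, under quotients of subsemigroups. We use the pseudovarieties $\bA$ of aperiodic semigroups, $\bG$ of groups, $\Ab$ of abelian groups, and $\Ab_m$ of abelian groups of exponent dividing $m\geq 2$. A \emph{$\bV$-morphism} is a surjective morphism from $A^+$ onto a member of $\bV$. Given a surjective morphism $\alpha:A^+\to S$, a set $T\subseteq S$ is \emph{$\bV$-pointlike} if every $\bV$-morphism has a class whose image under $\alpha$ contains $T$. These sets form the optimal imprint of~\cite{PZ16}.

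\head{Block products.}
The \emph{block product} $T\bp S$ consists of the pairs $(F,s)$ with $F:S^1\times S^1\to T$ and $s\in S$. The product of $(F,s)$ and $(F',s')$ is $(F'',ss')$, where $F''(p,q)=F(p,s'q)\,F'(ps,q)$. A morphism from $A^+$ into $T\bp S$ is given by a morphism $\eta:A^+\to S$ and a map $\gamma:S^1\times A\times S^1\to T$. We denote it by $\eta^\gamma$. It sends $w$ to $\eta(w)$ together with all the values
\[
\gamma_{p,q}(w)=\prod_{i=1}^{|w|}\gamma\bigl(p\,\eta(w_{<i}),\,w_i,\,\eta(w_{>i})\,q\bigr)\qquad(p,q\in S^1).
\]
For a pseudovariety of groups $\bH$, we let $\bH\bb\bV$ be the pseudovariety generated by all $G\bp S$ with $G\in\bH$ and $S\in\bV$. The Mal'cev product $\bA\mal\bV$ consists of the divisors of those semigroups that have a morphism into a member of $\bV$ which is injective on subgroups. The following facts are standard~\cite{RS09,Str94}.
\begin{enumerate}[label=(P\arabic*)]
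\item\label{P1} A direct product of block products embeds into the block product of the direct products. Hence every morphism from $A^+$ into a member of $\bH\bb\bV$ factors through some $\eta^\gamma$, where $\eta$ maps into a member of $\bV$ and $\gamma$ into a member of $\bH$.
\item\label{P2} We have $\bA\mal(\bA\mal\bV)=\bA\mal\bV$. If $T\in\bA$ and $S\in\bV$, then $T\bp S\in\bA\mal\bV$.
\end{enumerate}

\section{Quantifier Hierarchies and Separation}\label{sec:logic}

\head{Quantifiers.}
First-order formulas use the order on positions and one unary predicate per letter. Let $G$ be a group with a fixed enumeration, let $g\in G$, and let $(\psi_h)_{h\in G}$ be formulas. The formula $Q^g y.(\psi_h)_{h\in G}$ is evaluated as follows. Each position $y$ receives the first $h$ such that $\psi_h$ holds at $y$, or the identity if there is none. The formula is true when the product of these elements, from left to right, is $g$. If $G\in\bH$, we call this an \emph{$\bH$-quantifier}. Up to Boolean combinations, $\Ab_m$-quantifiers amount to the modular quantifiers $\exists^{r\bmod m}$, and $\Ab$-quantifiers to modular quantifiers with arbitrary moduli.

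\head{Hierarchies.}
Fix a sequence $\bH_1,\bH_2,\dots$ in which each term is $\bG$, $\Ab$ or some $\Ab_m$. Let $\Phi_0$ be first-order logic. Let $\Phi_{n+1}$ be the closure under Boolean connectives and first-order quantifiers of $\Phi_n$ and of the formulas obtained by applying one $\bH_{n+1}$-quantifier to formulas of $\Phi_n$. Free variables are allowed throughout. Note that $\Phi_n$ is closed under relativization to an interval. On the algebraic side, we define
\[
\bV_0=\bA,\qquad \bV_{n+1}=\bA\mal(\bH_{n+1}\bb\bV_n).
\]
Constant sequences give the hierarchies of the introduction. They are infinite. In the modular case, the groups in $\bV_n$ have derived length at most $n$. In the group case, the two-sided complexity of~\cite{RS09} is unbounded. We can now state our main result.

\begin{theorem}\label{thm:main}
Let $n\geq0$.
\begin{enumerate}
\item\label{main1} A language is definable in $\Phi_n$ if and only if it is recognized by a $\bV_n$-morphism.
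\item\label{main2} One can decide whether two regular languages can be separated by a sentence of $\Phi_n$. More generally, the $\bV_n$-pointlike sets of a finite semigroup are computable.
\end{enumerate}
The algorithm takes $n$ and $\bH_1,\dots,\bH_n$ as part of its input.
\end{theorem}

The first item is the kind of statement one expects from the block product principle~\cite{Str94}. We prove it together with the second. One direction is immediate. Call a formula with $r$ free variables \emph{$\bV$-recognizable} if there is a morphism from $(A\times\{0,1\}^r)^+$ into a member of $\bV$ such that the truth of the formula depends only on the image of the word with the variables marked.

\begin{lemma}\label{lem:logalg}
Every formula of $\Phi_n$ is $\bV_n$-recognizable.
\end{lemma}

\begin{proof}
Atomic formulas are $\bA$-recognizable, and Boolean connectives are handled by direct products. Suppose that $\beta$, with values in $S$, recognizes the formulas to which a quantifier on $y$ is applied. Let $\eta(c)=\beta(c,0)$, where the last bit marks $y$. The element $p\,\beta(c,1)\,q$ determines the contribution $\gamma(p,c,q)$ of a position with label $c$ in context $(p,q)$. This contribution lies in $G$ for a group quantifier, and in the aperiodic monoid $(\{0,1\},\vee)$ for $\exists$. Then $\eta^\gamma$ recognizes the quantified formula. We conclude by the definition of $\bV_n$ and~\ref{P2}.
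\end{proof}

\begin{corollary}\label{cor:depth}
Given a regular language, one can compute the least nesting depth of modular quantifiers needed to define it, or determine that none suffices. The same holds for a fixed modulus and for group quantifiers. Given a finite semigroup $S$, one can compute the least number of group factors in a product $T_r\bp(\cdots\bp(T_2\bp T_1))$ of groups and aperiodic semigroups that $S$ divides.
\end{corollary}

\begin{proof}
A language is definable with modular quantifiers if and only if all groups in its syntactic semigroup are solvable. For modulus $m$, their orders must also divide a power of $m$~\cite{STT95,Str94}. With group quantifiers, every regular language is definable~\cite{BIS90}. Once we know that some level suffices, we test the levels in turn.

Now take $\bH_i=\bG$ for all $i$. A product as in the statement with at most $n$ groups lies in $\bV_n$ by~\ref{P2}. Conversely, if $S\in\bV_n$, then $S$ divides a direct product of syntactic semigroups of $\Phi_n$-definable languages. The proof of Lemma~\ref{lem:logalg} recognizes each of them by an iterated block product with at most $n$ groups. At each direct product, one inserts trivial factors to align the two sequences and applies~\ref{P1}. So the number sought is the least $n$ with $S\in\bV_n$, that is, the least $n$ for which no $\bV_n$-pointlike set has two elements.
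\end{proof}

The level of a language cannot be read off the groups in its syntactic semigroup.

\begin{example}\label{ex:main}
Let $L\subseteq\{a,b\}^+$ consist of the words in which the number of $b$'s followed by a maximal block of $a$'s of even length is a multiple of $3$. Two nested modular quantifiers define $L$. Its syntactic semigroup is a union of abelian groups, so its two-sided complexity in the sense of~\cite{RS09} is $1$. Yet $L$ is not at level $1$, even with arbitrary groups.

Indeed, let $\eta$ map into an aperiodic semigroup and $\gamma$ into a group $G$. Take a large multiple $\nu$ of $6|G|$, and let $u_i=ba^{2\nu+i}$. All $u_i$ have the same image under $\eta$. Let $f$ be its idempotent power. For fixed $p,q$, we have $\gamma_{pf,fq}(u_i)=gh^ig'$, where $g,h,g'$ do not depend on $i$. Hence $w=u_1u_0^{\nu-1}u_1u_2^{\nu-1}$ satisfies $\gamma_{pf,fq}(w)=1$, and $\eta^\gamma(w^3)=\eta^\gamma(w^2)$. So $w$ has an aperiodic image under every $\bV_1$-morphism. However, $w^j\in L$ exactly when $3$ divides $j$.
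\end{example}

\section{Separation Algorithm}\label{sec:algo}

We first define the general problem and explain how it yields Theorem~\ref{thm:main}. We then give the algorithm for level $0$, and finally the reduction from one level to the previous one.

\subsection{Definition}

\head{Graphs.}
A \emph{graph} is a finite directed multigraph with edges labeled by letters, and with two distinct \emph{terminals}: a \emph{source} with no incoming edge and a \emph{target} with no outgoing edge. Paths are directed, nonempty, and may repeat edges. A path is \emph{complete} if it goes from the source to the target. Homomorphisms preserve incidence, labels and terminals.

We describe graphs in CMSO, which is monadic second-order logic with quantification over sets of vertices and of edges, and with tests on the sizes of sets modulo constants. A property of graphs is \emph{hereditary} if, whenever $\Gamma$ has it and there is a homomorphism $\Gamma'\to\Gamma$, the graph $\Gamma'$ has it too.

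\head{Cayley graphs and routings.}
Let $\eta:A^+\to S$ be a surjective morphism. The \emph{two-sided Cayley graph} $\Gamma_\eta$ has the two terminals and one vertex $\langle p,q\rangle$ for each $p,q\in S$. By convention, $\langle1,s\rangle$ is the source and $\langle s,1\rangle$ is the target, for all $s\in S$. Each triple $(p,a,q)\in S^1\times A\times S^1$ is an edge with label $a$ from $\langle p,\eta(a)q\rangle$ to $\langle p\,\eta(a),q\rangle$. A word $w$ labels the \emph{canonical} complete path, whose $i$-th edge is $(\eta(w_{<i}),w_i,\eta(w_{>i}))$. The first edge of any complete path determines the image of its label under $\eta$.

A \emph{$\Phi_n$-routing} into a graph $\Gamma$ consists of a formula $\psi_e(y)\in\Phi_n$ for each edge $e$. In every word $w$, each position must satisfy exactly one of them, and the edges so selected must form a complete path with label $w$.

\begin{theorem}\label{thm:graph}
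Let $n\geq0$, and let $\varphi$ be a CMSO sentence that defines a hereditary property. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item\label{ga} There is a $\bV_n$-morphism $\eta$ such that $\Gamma_\eta\models\varphi$.
\item\label{gb} There is a $\Phi_n$-routing into some graph that satisfies $\varphi$.
\end{enumerate}
Moreover, given $\varphi$ and $\bH_1,\dots,\bH_n$, one can decide whether they hold.
\end{theorem}

\begin{proof}[Proof that \ref{gb} implies \ref{ga}]
Consider a routing into $\Gamma\models\varphi$. By Lemma~\ref{lem:logalg}, there is a $\bV_n$-morphism $\eta$ such that the edge selected at position $i$ depends only on $(\eta(w_{<i}),w_i,\eta(w_{>i}))$. This maps the edges of $\Gamma_\eta$ to those of $\Gamma$. Any edge entering a nonterminal vertex of $\Gamma_\eta$ and any edge leaving it are consecutive in some canonical path. So the map is a homomorphism, and $\Gamma_\eta\models\varphi$.
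\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} at level $n$, from Theorem~\ref{thm:graph} at level $n$]
Let $L_1,\dots,L_r$ be regular languages. Let $\varphi$ state that no edge leaving the source begins, for every $i$, a complete path with label in $L_i$. This property is hereditary. It is expressible in CMSO, as reachability in products with automata. Consider two statements.
\begin{enumerate}[label=(\roman*)]
\item Some $\bV_n$-morphism has no class that meets all the $L_i$.
\item Some finite partition of $A^+$ into $\Phi_n$-definable languages has no block that meets all the $L_i$.
\end{enumerate}
Statement (i) implies~\ref{ga}, by the remark on first edges. Statement~\ref{gb} implies (ii), by classifying words according to their first edge. Statement (ii) implies (i) by Lemma~\ref{lem:logalg}. So all four are equivalent and decidable. Applying this to a language and its complement gives Item~\ref{main1}. Applying it to two languages gives separation. Applying it to the languages $\alpha^{-1}(t)$, for $t\in T$, tests whether $T$ is pointlike.
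\end{proof}

From now on, $\varphi$ is a fixed CMSO sentence defining a hereditary property.

\subsection{An Algorithm for Level Zero}

\head{Expressions and types.}
An \emph{expression} is a graph built from single edges by three operations on disjoint copies.
\begin{itemize}[leftmargin=*]
\item The \emph{series} composition $EF$ identifies the target of $E$ with the source of $F$.
\item The \emph{parallel} composition $E+F$ identifies the two sources, and the two targets.
\item The \emph{loop} $E[F]E'$ merges the target of $E$, both terminals of $F$ and the source of $E'$ into one vertex. Its source is that of $E$, and its target is that of $E'$.
\end{itemize}
By Courcelle's theorem~\cite{Cou90}, one can compute from $\varphi$ a finite quotient $\TT$ of the algebra of expressions in which the class of an expression determines whether it satisfies $\varphi$. Explicitly, two expressions are identified when they satisfy the same sentences with the quantifier rank and moduli of $\varphi$. We call the elements of $\TT$ \emph{types}. Under series composition, $\TT$ is a semigroup. We let
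\[
N=2^{\TT},\qquad \rho(a)=\{\text{the type of a single edge labeled }a\}\in N .
\]
A set $U\subseteq\TT$ is \emph{safe} if every parallel composition of members of $U$ satisfies $\varphi$.

\head{Saturation.}
A subset $B$ of $N$ is \emph{basic} if it is a singleton or a subgroup. The products of at least $\omega$ elements of $B$ then form a group $\overline B$, whose identity we denote by $e_B$. We define $B^\sharp\in N$ by
\[
B^\sharp=\bigl\{\tau[\sigma_1+\dots+\sigma_r]\tau' \;\bigm|\; \tau,\tau'\in\textstyle\bigcup\overline B,\ \ r\geq1,\ \ \sigma_1,\dots,\sigma_r\in\bigcup B\bigr\}.
\]
Multiplying $\bigcup\overline B$ by $e_B$ on either side leaves it unchanged. Therefore,
\begin{equation}\label{eq:pad}
e_B\,B^\sharp=B^\sharp=B^\sharp e_B .
\end{equation}
A set $X\subseteq N$, possibly empty, is \emph{closed} if it is closed under products and contains $B^\sharp$ for every basic $B\subseteq X$. Let $\Sat$ be the least closed set containing $\rho(a)$ for all $a\in A$. It is computable. At level $0$, the algorithm tests whether $\bigcup\Sat$ is safe. This is the saturation procedure of~\cite{PZ16}, run on types of graphs and enriched with loops.

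\subsection{Removing One Level}

Let $\Gamma$ be a graph, and attach a closed set $K_v\subseteq N$ to each vertex $v$. Write $K_v^1=K_v\cup\{1\}\subseteq N^1$. For a path $\pi$ through $v_0,\dots,v_r$ with label $a_1\cdots a_r$, let
\[
\Val(\pi)=K_{v_0}^1\,\{\rho(a_1)\}\,K_{v_1}^1\cdots\{\rho(a_r)\}\,K_{v_r}^1\subseteq N .
\]
Note that $\Val(\pi\pi')=\Val(\pi)\Val(\pi')$. An \emph{$\bH$-certificate} for $\Gamma$ is such a family $(K_v)$ together with a labeling $\gamma$ of the edges by elements of a group in $\bH$, subject to two conditions. Here $\gamma(\pi)$ is the product of the labels along $\pi$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} If $\pi$ is a closed path at $v$ and $\gamma(\pi)=1$, then $\Val(\pi)\subseteq K_v$.
\item\label{C2} The union of all sets $x\in\Val(\pi)$, over all complete paths $\pi$, is safe.
\end{enumerate}
Intuitively, $\gamma$ is the product that a new layer of quantifiers computes. On the closed paths that it fails to detect, only first-order logic is left, and this is why $K_v$ has to be closed. Having an $\bH$-certificate is hereditary, since certificates pull back along homomorphisms.

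The correctness of the algorithm rests on four propositions.

\begin{proposition}[Soundness]\label{prop:sound}
Let $\eta$ be a surjective morphism such that $\Gamma_\eta\models\varphi$.
\begin{enumerate}
\item If $\eta$ is a $\bV_0$-morphism, then $\bigcup\Sat$ is safe.
\item Assume that Item~\ref{main1} of Theorem~\ref{thm:main} holds at level $n$. If $\eta$ is a $\bV_{n+1}$-morphism, then $\Gamma_\mu$ has an $\bH_{n+1}$-certificate for some $\bV_n$-morphism $\mu$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Completeness]\label{prop:complete}\leavevmode
\begin{enumerate}
\item If $\bigcup\Sat$ is safe, then there is a $\Phi_0$-routing into a graph that satisfies $\varphi$.
\item If there is a $\Phi_n$-routing into a graph that has an $\bH_{n+1}$-certificate, then there is a $\Phi_{n+1}$-routing into a graph that satisfies $\varphi$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:define}
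Let $\bH$ be $\bG$ or $\Ab_m$. One can compute from $\varphi$ and $\bH$ a CMSO sentence $\varphi_{\bH}$ that defines the graphs having an $\bH$-certificate.
\end{proposition}

\begin{proposition}\label{prop:moduli}
Let $k=|N^1|$ and $m=(k!)^{2^{k^2}}$. If there is a $\Phi_n$-routing into a graph that has an $\Ab$-certificate, then there is one into a graph that has an $\Ab_m$-certificate.
\end{proposition}

We prove them in the next four sections. Let us first use them.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
We argue by induction on $n$, for all $\varphi$ at once. We already know that~\ref{gb} implies~\ref{ga}. At level $0$, the first items of Propositions~\ref{prop:sound} and~\ref{prop:complete} show that both are equivalent to the safety of $\bigcup\Sat$.

Assume the theorem at level $n$, so that Theorem~\ref{thm:main} also holds at level $n$. Let $\bH=\Ab_m$ with $m$ as in Proposition~\ref{prop:moduli} if $\bH_{n+1}=\Ab$, and let $\bH=\bH_{n+1}$ otherwise. Suppose that~\ref{ga} holds for $\varphi$ at level $n+1$. Proposition~\ref{prop:sound} gives a $\bV_n$-morphism $\mu$ such that $\Gamma_\mu$ has an $\bH_{n+1}$-certificate. The classes of $\mu$ are $\Phi_n$-definable. By relativization, the canonical paths form a $\Phi_n$-routing into $\Gamma_\mu$. Using Proposition~\ref{prop:moduli} if needed, we see that~\ref{gb} holds for $\varphi_\bH$ at level $n$.

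Since $\bH\subseteq\bH_{n+1}$, this last statement implies~\ref{gb} for $\varphi$ at level $n+1$, by Proposition~\ref{prop:complete}. Hence~\ref{ga} and~\ref{gb} for $\varphi$ at level $n+1$ are both equivalent to~\ref{gb} for $\varphi_\bH$ at level $n$, which is decidable by induction.
\end{proof}

\section{Soundness of the Algorithm}\label{sec:sound}

We prove Proposition~\ref{prop:sound}. Fix a surjective morphism $\eta:A^+\to S$ with $\Gamma_\eta\models\varphi$. An expression \emph{fits from $u$ to $v$} if it has a map into $\Gamma_\eta$ that preserves incidence and labels, and sends its source to $u$ and its target to $v$. We allow $u=v$. For $t\in S$, let $\theta(t)\in N$ be the set of types of those expressions that fit from $\langle p,tq\rangle$ to $\langle pt,q\rangle$ for all $p,q\in S^1$. The definitions give
\begin{equation}\label{eq:lax}
\rho(a)\subseteq\theta(\eta(a))\qquad\text{and}\qquad\theta(t)\,\theta(t')\subseteq\theta(tt').
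\end{equation}
Taking $p=q=1$, each type in $\theta(t)$ is that of an expression with a homomorphism into $\Gamma_\eta$. A parallel composition of such expressions also has one, so it satisfies $\varphi$. Thus
\begin{equation}\label{eq:safe}
\textstyle\bigcup_{t\in S}\theta(t)\ \text{ is safe.}
\end{equation}

\begin{lemma}\label{lem:closed}
Let $T$ be an aperiodic subsemigroup of $S$, or the empty set. Then the set $X_T=\{x\in N\mid x\subseteq\theta(t)\text{ for some }t\in T\}$ is closed.
\end{lemma}

\begin{proof}
Closure under products follows from~\eqref{eq:lax}. Let $B\subseteq X_T$ be basic. We first find an idempotent $t\in T$ and elements $t_x\in T$, for $x\in B$, such that
\[
x\subseteq\theta(t_x),\qquad t\,t_x=t_x\,t=t,\qquad \textstyle\bigcup\overline B\subseteq\theta(t).
\]
If $B=\{x\}$, choose $t_x\in T$ with $x\subseteq\theta(t_x)$, and let $t$ be its idempotent power. All high powers of $t_x$ equal $t$, so the conditions hold by~\eqref{eq:lax}. Suppose now that $B$ is a group. The semigroup $\{(s,x)\in T\times B\mid x\subseteq\theta(s)\}$ projects onto $B$. Being finite, it has a subgroup that projects onto $B$. The first projection of that subgroup is a subgroup of $T$, hence a singleton $\{t\}$. We take $t_x=t$ for all $x$.

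Fix $p,q\in S^1$ and let $v=\langle pt,tq\rangle$. An expression witnessing a type of $\theta(t)$ fits from $\langle p,tq\rangle$ to $v$, and from $v$ to $\langle pt,q\rangle$. One witnessing a type of $\theta(t_x)$ fits from $v$ to $v$. So any loop $E[F_1+\dots+F_r]E'$ built from such witnesses fits from $\langle p,tq\rangle$ to $\langle pt,q\rangle$. This proves $B^\sharp\subseteq\theta(t)$.
\end{proof}

If $S$ is aperiodic, the lemma gives $\Sat\subseteq X_S$, and $\bigcup\Sat$ is safe by~\eqref{eq:safe}. This is the first item of the proposition. The second one relies on the following lemma.

\begin{lemma}\label{lem:lists}
Under the hypotheses of the second item, there are a $\bV_n$-morphism $\mu$ and a labeling $\gamma^*$ of the edges of $\Gamma_\mu$ by a group of $\bH_{n+1}$ with the following property. If $w$ labels a closed path $\pi$ with $\gamma^*(\pi)=1$, then $\eta(w)$ is aperiodic.
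\end{lemma}

Before proving the lemma, we finish the proof of the proposition. For a vertex $v$ of $\Gamma_\mu$, let $T_v\subseteq S$ be the set of images under $\eta$ of the labels of closed paths at $v$ with $\gamma^*$-value $1$. It is empty or an aperiodic subsemigroup. So $K_v=X_{T_v}$ is closed. Let $\pi$ be a path and $x\in\Val(\pi)$. Each factor of $x$ taken from some $K_u$ is witnessed by a closed path at $u$ with $\gamma^*$-value $1$. Insert these closed paths into $\pi$. We get a path with the same endpoints and the same $\gamma^*$-value, whose label $w$ satisfies $x\subseteq\theta(\eta(w))$ by~\eqref{eq:lax}. This yields~\ref{C1}, and it yields~\ref{C2} by~\eqref{eq:safe}.

\begin{proof}[Proof of Lemma~\ref{lem:lists}]
By~\ref{P1} and the definition of the Mal'cev product, there are $\beta:A^+\to S_0$ with $S_0\in\bV_n$, and $\gamma:S_0^1\times A\times S_0^1\to G$ with $G\in\bH_{n+1}$, such that $\eta(w)$ is aperiodic whenever $\beta^\gamma(w)$ is.

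For $u\in A^*$, enumerate the suffixes of $u$ from the longest to the empty one. Let $\ell(u)$ be the list of their images under $\beta$, keeping only the first occurrence of each element. The \emph{rank} of a suffix $z$ of $u$ is the index of $\beta(z)$ in $\ell(u)$. The list $\ell(ua)$ is obtained from $\ell(u)$ by multiplying each entry by $\beta(a)$, appending $1$ and deleting repetitions. Hence the rank of $za$ in $ua$ is at most the rank of $z$ in $u$. Define a list $r(u)$ symmetrically, using prefixes.

The classes of $\beta$ are $\Phi_n$-definable by hypothesis. So the words with given lists $\ell$ and $r$ form a $\Phi_n$-definable language, and there is a $\bV_n$-morphism $\mu$ such that $\mu(u)$ determines $\ell(u)$ and $r(u)$. We write $\ell(p)$ and $r(p)$ for the lists determined by $p$. We label each edge of $\Gamma_\mu$ by an element of a power of $G$:
\[
\gamma^*(p,a,q)=\Bigl(\gamma\bigl(p_0\,\ell(p)_j,\ a,\ r(q)_{j'}\,q_0\bigr)\Bigr)_{j,\,j',\,p_0,\,q_0}.
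\]
Here $j,j'\leq|S_0^1|$ and $p_0,q_0\in S_0^1$. A coordinate is $1$ when $j$ or $j'$ is out of range.

Let $\pi$ be a closed path at $\langle p,q\rangle$ with label $w$ and $\gamma^*(\pi)=1$. Then $p\,\mu(w)=p$ and $\mu(w)\,q=q$, and the $i$-th edge of $\pi$ is $(p\,\mu(w_{<i}),w_i,\mu(w_{>i})\,q)$. Choose $u$ with $\mu(u)=p$. As $z$ runs through the prefixes of $www\cdots$, the rank of $z$ in $uz$ does not increase. So it is eventually a constant $j$. By this argument and its mirror image, there are $j,j'$ such that for all large $h$ and all $i$,
\[
\beta(w^hw_{<i})=\ell\bigl(p\,\mu(w_{<i})\bigr)_j\qquad\text{and}\qquad\beta(w_{>i}w^h)=r\bigl(\mu(w_{>i})\,q\bigr)_{j'}.
\]
In particular, $\beta(w^h)$ is a constant $s$ for large $h$. The coordinate $(j,j',p_0,q_0)$ of $\gamma^*(\pi)$ is then $\gamma_{p_0s,\,sq_0}(w)$, which is therefore $1$. For large $h$, we obtain
\[
\gamma_{p_0,q_0}(w^{2h+1})=\gamma_{p_0,\,sq_0}(w^h)\cdot\gamma_{p_0s,\,sq_0}(w)\cdot\gamma_{p_0s,\,q_0}(w^h)=\gamma_{p_0,q_0}(w^{2h}).
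\]
Thus $\beta^\gamma(w)$ is aperiodic, and so is $\eta(w)$.
\end{proof}

\section{Completeness of the Algorithm}\label{sec:complete}

We prove Proposition~\ref{prop:complete} by showing that first-order logic can route words through expressions. The construction works for any finite semigroup $N$ and any map $B\mapsto B^\sharp$ on its basic sets that satisfies~\eqref{eq:pad}. We state it in this generality, because Section~\ref{sec:moduli} applies it to another semigroup.

\head{Valued expressions.}
A \emph{closed system} on a finite set $W$ is a family of sets $X(u,v)\subseteq N$, for $u,v\in W$, such that $X(u,v)X(v,v')\subseteq X(u,v')$ and each $X(u,u)$ is closed. Let $C$ be a finite alphabet in which each letter has a \emph{sort} $(u,v)\in W^2$ and a \emph{value} in $X(u,v)$. We define \emph{valued expressions} over $C$ by induction.
\begin{itemize}[leftmargin=*]
\item A letter, seen as a single edge, is a valued expression.
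\item If $E,F$ have sorts $(u,v)$ and $(v,v')$, then $EF$ has sort $(u,v')$. Its value is the product of their values.
\item Let $B\subseteq X(u,u)$ be basic, and let $E_1,\dots,E_\omega$, $F_1,\dots,F_r$, $E'_1,\dots,E'_\omega$ have sort $(u,u)$ and values in $B$. Then
\begin{equation}\label{eq:loop}
(E_1\cdots E_\omega)\,[F_1+\dots+F_r]\,(E'_1\cdots E'_\omega)
\end{equation}
is a valued expression of sort $(u,u)$ and value $B^\sharp$.
\end{itemize}
The value of an expression of sort $(u,v)$ lies in $X(u,v)$. A word over $C$ is \emph{well sorted} if its letters can be composed in series. A \emph{parser} for a set of well sorted words is a finite set $\cE$ of valued expressions, together with first-order formulas. In each word of the set, the formulas must select an expression of $\cE$ with the same sort, and a complete path in it labeled by the word. As for routings, the path is given by one formula per edge.

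\begin{proposition}\label{prop:parser}
The set of all well sorted words has a parser.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:complete} from Proposition~\ref{prop:parser}]
Suppose that each letter of $C$ stands for some $a\in A$ and has value $\rho(a)$. Then the type of a valued expression, read over $A$, belongs to its value. This is immediate by induction, using the definition of $B^\sharp$.

For the first item, take a single sort with $X(u,u)=\Sat$, and $C=A$. The parser is a $\Phi_0$-routing into the parallel composition of the expressions of $\cE$. This graph satisfies $\varphi$ because $\bigcup\Sat$ is safe.

For the second item, consider a $\Phi_n$-routing into $\Gamma$ and a certificate $(K_v),\gamma$ with values in $G\in\bH_{n+1}$. Let $W$ be the set of pairs $(v,g)$ of a vertex of $\Gamma$ and an element of $G$. Define $X((v,g),(v,g))=K_v$. For distinct pairs, let $X((u,g),(v,g'))$ be the union of the sets $\Val(\pi)$ over all paths $\pi$ from $u$ to $v$ with $g\,\gamma(\pi)=g'$. By~\ref{C1}, this is a closed system. For each edge $e$ from $u$ to $v$ with label $a$, and each $g\in G$, put a letter $(e,g)$ in $C$. Its sort is $((u,g),(v,g\,\gamma(e)))$ and its value is $\rho(a)$.

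Given $w\in A^+$, annotate each position with the edge chosen by the routing and with the $\gamma$-value of the preceding part of the path. This takes one $\bH_{n+1}$-quantifier over formulas of $\Phi_n$, and it produces a well sorted word. Applying the parser to it is still done in $\Phi_{n+1}$. We obtain a $\Phi_{n+1}$-routing into the parallel composition of the expressions of $\cE$ whose sort has the form $((\text{source},1),(\text{target},g))$. The value of each of them belongs to $\Val(\pi)$ for some complete path $\pi$. By~\ref{C2}, their parallel composition satisfies $\varphi$.
\end{proof}

It remains to prove Proposition~\ref{prop:parser}. We use the fact that parsers compose. Suppose that a first-order formula cuts words into factors, and that a parser with expressions $\cE$ applies to each factor. This turns a word into a word over the alphabet $\cE$, whose letters have sorts and values. If a second parser applies to the new word, we substitute expressions for letters and relativize the formulas. The result is a parser for the original words. We begin with a single sort.

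\begin{lemma}\label{lem:onesort}
Let $X\subseteq X(u,u)$ be closed. If all letters of $C$ have sort $(u,u)$ and values in $X$, then $C^+$ has a parser whose expressions have values in $X$.
\end{lemma}

\begin{proof}
Let $D$ be the set of values of the letters. We use induction on $|X|$ and then on $|D|$.

\head{Case 1: $D$ is a singleton or generates a group.}
Let $B$ be $D$ or that group. A word of length less than $2\omega$ is parsed as the series composition of its letters. A longer word is parsed by~\eqref{eq:loop}, where the $E_i$ are its first $\omega$ letters, the $E'_i$ are its last $\omega$ letters, and the $F_i$ are all the letters of $C$.

\head{Case 2: otherwise.}
If $xX=X=Xx$ held for all $x\in D$, the semigroup generated by $D$ would be cancellative, hence a group. By symmetry, we may thus assume that $xX\subsetneq X$ for some $x\in D$. The subsemigroup $xX$ is closed. Indeed, for a basic $B\subseteq xX$, we have $B^\sharp=e_BB^\sharp\in xX\cdot X\subseteq xX$.

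Let $C_1$ be the set of letters with value $x$, and let $C_2=C\setminus C_1$. By induction on $|D|$, both $C_1^+$ and $C_2^+$ have parsers with values in $X$. Every word factors uniquely as $z\,z_1\cdots z_r\,z'$, with $z\in C_2^*$, $z_i\in C_1^+C_2^+$ and $z'\in C_1^*$. This factorization is first-order definable. Parse each $z_i$ as the series composition of its first letter, the rest of its $C_1$-part (if any), and its $C_2$-part. This uses finitely many expressions, all with values in $xX$. By induction on $|X|$, the words over these expressions have a parser with values in $xX$. Composing gives a parser for $z_1\cdots z_r$. Finally, we put the nonempty ones among $z$, $z_1\cdots z_r$ and $z'$ in series.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parser}]
For $U\subseteq W$, consider the well sorted words in which any two consecutive letters meet at an element of $U$. We build a parser for them by induction on $|U|$. If $U$ is empty, they are single letters. Otherwise, choose $u\in U$ and cut the word wherever two letters meet at $u$. Each of the resulting factors $z_0,\dots,z_r$ is parsed by induction. The expressions for $z_1,\dots,z_{r-1}$ have sort $(u,u)$ and values in $X(u,u)$, so Lemma~\ref{lem:onesort} applies to their sequence. We compose the parsers and add $z_0$ and $z_r$ in series.
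\end{proof}

\section{Defining Certificates}\label{sec:define}

We prove Proposition~\ref{prop:define}. Given a graph $\Gamma$ and closed sets $(K_v)$, we define an automaton whose alphabet is the set of edges of $\Gamma$. Its states are the pairs $(v,x)$ with $x\in N^1$. For each edge $e$ from $u$ to $v$, each $x\in N^1$ and each $y\in\Val(e)$, it has a transition from $(u,x)$ to $(v,xy)$ labeled by $e$. A path $\pi$ from $u$ to $v$ then labels a run from $(u,1)$ to $(v,x)$ if and only if $x\in\Val(\pi)$. By \emph{component} we mean a strongly connected component of this automaton.

There are boundedly many states over each vertex and boundedly many transitions over each edge. So a CMSO sentence on $\Gamma$ can guess $(K_v)$, and can then quantify over sets of states and of transitions. In particular, it can express reachability, and hence~\ref{C2}.

Call a pair of states $(s,s')$ \emph{$\bH$-linked} if, for every labeling $\gamma$ of the edges by a group of $\bH$, some run from $s$ to $s'$ has $\gamma$-value $1$. As $\bH$ is closed under finite products, a single labeling refutes all the pairs that are not linked. Therefore, some $\gamma$ satisfies~\ref{C1} if and only if $x\in K_v$ whenever $x\in N$ and the pair $((v,1),(v,x))$ is $\bH$-linked. It remains to express in CMSO that two distinct states $s,s'$ over the same vertex are linked.

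\head{All groups.}
For each transition from $s_1$ to $s_2$ with label $e$ that lies inside a component, add a transition from $s_2$ to $s_1$ with label $e^{-1}$. We use Ash's theorem~\cite{Ash91} in the following form, which is the characterization of group separation in~\cite{PZgr} with $\{\varepsilon\}$ as one of the two languages.
\begin{quote}
The pair $(s,s')$ is $\bG$-linked if and only if the extended automaton has a run from $s$ to $s'$ whose label reduces to the empty word by deleting factors $ee^{-1}$ and $e^{-1}e$.
\end{quote}
These pairs form the least reflexive and transitive relation $R$ with the following closure property, where $d$ is an edge or the inverse of one. If $s\xrightarrow{d}s_1$, $(s_1,s_2)\in R$ and $s_2\xrightarrow{d^{-1}}s'$, then $(s,s')\in R$. This relation only connects states over the same vertex. So it is coded by a bounded tuple of sets of vertices, and the least fixpoint is definable in CMSO.

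\head{A fixed modulus.}
The pair $(s,s')$ is $\Ab_m$-linked if and only if some run from $s$ to $s'$ reads each edge of $\Gamma$ a multiple of $m$ times. We claim that this holds if and only if there are a simple run $P$ from $s$ to $s'$ and a map $f$ from transitions to $\ZZ_m$ such that:
\begin{itemize}[leftmargin=*]
\item $f$ vanishes outside the transitions that lie inside a component visited by $P$;
\item at each state, the incoming and outgoing values of $f$ have the same sum;
\item for each edge $e$, the number of transitions of $P$ labeled $e$, plus the sum of $f$ over all transitions labeled $e$, is $0$ modulo $m$.
\end{itemize}
Given a run, erase its cycles to get $P$, and let $f$ count the erased transitions. The run $P$ still visits all the components that the original run visited. Conversely, inside a component, $f$ is a combination of the fundamental cycles of a spanning tree, so it lifts to an integer circulation. Adding a large multiple of $m$ times a positive circulation makes the lift positive on the whole component. By Euler's theorem, it then counts the transitions of a closed run, which we insert into $P$. This proves the claim. All three conditions are expressible in CMSO, which completes the proof of Proposition~\ref{prop:define}.

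\section{Bounding the Moduli}\label{sec:moduli}

We prove Proposition~\ref{prop:moduli}. Fix a $\Phi_n$-routing into $\Gamma$, and a certificate $(K_v),\gamma$ in an abelian group of exponent $M$. We have no control over $M$. We shall refine $\Gamma$ into a graph on which counting edges modulo $m$ is at least as informative as $\gamma$.

We use the automaton of Section~\ref{sec:define}, which has $k\geq2$ states over each vertex. A path $\pi$ of $\Gamma$ has a relation $R_\pi$ on $N^1$, given by the runs that it labels. It also has a vector $c_\pi$, which counts the occurrences of each edge modulo $M$. For a component $\cC$, let $\Lambda_\cC$ be the group generated by the vectors of the closed runs in $\cC$. Every element of $\Lambda_\cC$ is the vector of a closed run at any prescribed state of $\cC$. Indeed, negative coefficients can be made positive modulo $M$, and connecting cycles can be repeated $M$ times.

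\subsection{A Closed System}

The pairs $(R,c)$ of a relation and a vector form a finite semigroup, under composition and addition. Let $\widehat N$ be its semigroup of subsets. In this section, $\omega$ refers to $\widehat N$, and for a basic set $B\subseteq\widehat N$ we take $B^\sharp=\bigcup\overline B$. This satisfies~\eqref{eq:pad}.

For $x\in\widehat N$, let $R_x$ be the union of the relations that occur in $x$. The map $x\mapsto R_x$ is a morphism. In the monoid of relations on $N^1$, recall that $R$ is $\cJ$-below $R'$ if $R'$ is a factor of $R$. Let $d(R)$ be the number of relations strictly $\cJ$-above $R$, and put $m_x=(k!)^{d(R_x)}$. Since $d(R)<2^{k^2}$, the integer $k!\,m_x$ divides $m$.

When vertices $u,v$ are understood, a relation \emph{meets} a component $\cC$ if it contains a pair $(i,j)$ such that $(u,i)$ and $(v,j)$ are in $\cC$. Let $X(u,v)$ consist of the sets $x\in\widehat N$ with the following two properties.
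\begin{itemize}[leftmargin=*]
\item Every element of $x$ is $(R_\pi,c_\pi)$ for some path $\pi$ from $u$ to $v$.
\item For every component $\cC$ and all $(R,c),(R',c')\in x$ such that $R$ and $R'$ meet $\cC$, we have $m_x(c-c')\in\Lambda_\cC$.
\end{itemize}
We repeatedly use that a run between two states of $\cC$ stays in $\cC$. For instance, let $x\in X(u,u)$. If arbitrarily high powers of $R_x$ meet $\cC$, then $R_x$ has a cycle on states of $\cC$.

\begin{lemma}\label{lem:cycle}
Let $x\in X(u,u)$, and suppose that $R_x$ has a cycle of length $l$ on states of $\cC$. Then $l\,m_x\,c\in\Lambda_\cC$ for every $(R,c)\in x$ such that $R$ meets $\cC$. Moreover, $k!\,m_x\,c\in\Lambda_\cC$.
\end{lemma}

\begin{proof}
The cycle is realized by elements $(R_1,c_1),\dots,(R_l,c_l)$ of $x$ whose relations meet $\cC$, and $c_1+\dots+c_l\in\Lambda_\cC$. Add up the $l$ conditions $m_x(c-c_i)\in\Lambda_\cC$. For the last claim, take a shortest cycle, which has length at most $k$.
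\end{proof}

\begin{lemma}\label{lem:system}
The sets $X(u,v)$ form a closed system on the vertices of $\Gamma$.
\end{lemma}

\begin{proof}
Let $x\in X(u,v)$ and $y\in X(v,v')$. If the product of an element of $x$ and an element of $y$ meets $\cC$, then both factors do. Also, $m_x$ and $m_y$ divide $m_{xy}$. Hence $xy\in X(u,v')$.

Now let $B\subseteq X(u,u)$ be basic and $z=\bigcup\overline B$. We have just seen that $\overline B\subseteq X(u,u)$. It suffices to prove that $m_z\,c\in\Lambda_\cC$ whenever $(R,c)\in z$ and $R$ meets $\cC$. Choose $g\in\overline B$ containing $(R,c)$. As $R_g=R_g^{1+j\omega}$ for all $j$, the relation $R_g$ has a cycle on states of $\cC$. There are two cases.

Suppose that all elements of $\overline B$ have the same relation. Then $R_z=R_g$ is idempotent, hence transitive, and the cycle can be taken of length $1$. Since $m_z=m_g$, Lemma~\ref{lem:cycle} concludes.

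Otherwise, let $e=e_B$. We have $zz=z=eze$, so the idempotent $R_z$ is below the idempotent $R_e$. They are distinct, because $R_z=R_e$ would give $R_h=R_{he}=R_{hz}=R_z$ for every $h\in\overline B$. In a finite semigroup, distinct comparable idempotents are not $\cJ$-equivalent. So $R_z$ is strictly $\cJ$-below $R_e$, which is $\cJ$-equivalent to $R_g$. Therefore $k!\,m_g$ divides $m_z$, and Lemma~\ref{lem:cycle} concludes again.
\end{proof}

\subsection{The Refined Graph}

Apply Proposition~\ref{prop:parser} to this system. The letters are the edges $e$ of $\Gamma$, with their endpoints as sort and $\{(R_e,c_e)\}$ as value. Let $\Gamma'$ be the parallel composition of the expressions of the parser whose sort is (source, target). It has a homomorphism to $\Gamma$. Composing the routing with the parser gives a $\Phi_n$-routing into $\Gamma'$. For a path $\sigma$ of $\Gamma'$, we write $R_\sigma$ and $c_\sigma$ for the relation and the vector of its image in $\Gamma$. By induction on valued expressions, if $\sigma$ is a complete path of a valued expression, then $(R_\sigma,c_\sigma)$ belongs to its value.

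Pull the sets $K_v$ back to $\Gamma'$, and label the edges of $\Gamma'$ by distinct basis vectors of a power of $\ZZ_m$. We show that this is an $\Ab_m$-certificate. Condition~\ref{C2} is inherited from $\Gamma$. For~\ref{C1}, let $\pi$ be a closed path of $\Gamma'$ that uses each edge a multiple of $m$ times, and let $x\in\Val(\pi)$. The image of $\pi$ is a closed path at some vertex $v$ of $\Gamma$. Fix a run along it from $(v,1)$ to $(v,x)$. Let $\Lambda$ be the sum of the groups $\Lambda_\cC$ over the components that this run visits.

\begin{lemma}\label{lem:rim}
We have $c_\pi\in\Lambda$.
\end{lemma}

Granting the lemma, we insert closed runs into our run so as to cancel $c_\pi$. This gives a closed path of $\Gamma$ at $v$ whose vector is zero and which labels a run from $(v,1)$ to $(v,x)$. Its $\gamma$-value is $1$. So $x\in K_v$ by~\ref{C1} for $\Gamma$, which proves Proposition~\ref{prop:moduli}.

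\begin{proof}[Proof of Lemma~\ref{lem:rim}]
A \emph{petal} of $\Gamma'$ is an occurrence of a summand $F_i$ in a loop of the form~\eqref{eq:loop}. The \emph{rim} of a petal $F$ is the cycle formed by the edges of $F$ that lie in no smaller petal. Let $c_F$ be its vector. Every edge of a closed path lies on exactly one rim, and the path uses all edges of a given rim equally often. Hence
\[
c_\pi=\sum_F j_F\,c_F ,
\]
where each $j_F$ is a multiple of $m$. It suffices to prove that $m\,c_F\in\Lambda$ whenever $j_F>0$. We do this by induction, starting from the innermost petals.

Since $j_F\geq m\geq k+2$, the path $\pi$ contains at least $k+1$ full passages through $F$. Our run begins two of them in the same state. So the earlier one, say $\sigma$, starts a closed subpath $\pi_0$ of $\pi$ along which the run is closed. This part of the run lies in a component $\cC$. Let $B$ be the basic set of the loop to which $F$ belongs, and let $y\in B$ be the value of $F$. Then $(R_\sigma,c_\sigma)\in y$, and $R_\sigma$ meets $\cC$.

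We claim that $R_y$ has a cycle on states of $\cC$. If $B$ is a group, this follows from $R_y=R_y^{1+j\omega}$. Suppose that $B=\{y\}$. If $\pi_0$ only consists of passages through petals of this loop, it provides the cycle. Otherwise, $\pi_0$ leaves the loop and has to cross $E'_1\cdots E'_\omega$. Then the idempotent $R_y^\omega$ meets $\cC$, and so do all its powers. This proves the claim.

By Lemma~\ref{lem:cycle}, we get $m\,c_\sigma\in\Lambda$. Finally, $c_\sigma-c_F$ is a sum of vectors of rims of smaller petals used by $\pi$. The induction hypothesis gives $m\,c_F\in\Lambda$.
\end{proof}

\section{Conclusion}

Separation is decidable at every level of the hierarchies obtained by nesting modular or group quantifiers within first-order logic, and the least level of a regular language is computable. The argument replaces separation by a question on two-sided Cayley graphs that can be passed down from one level to the next.

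Several questions remain. Our algorithm is not elementary, and we have proved no lower bound. The proof extends to any pseudovariety of groups for which linked pairs are effectively definable in CMSO, and it would be interesting to know which ones have this property. Our parsers look both to the left and to the right of a position, so the method does not apply to wreath product decompositions. Finally, we have only considered finite words. Infinite words seem a natural next step, while the questions on trees raised in~\cite{PZ16} are not addressed here.

\begin{thebibliography}{99}\small

\bibitem{Alm99} J.~Almeida. Some algorithmic problems for pseudovarieties. \emph{Publ. Math. Debrecen}, 54:531--552, 1999.

\bibitem{Ash91} C.~J. Ash. Inevitable graphs: a proof of the type II conjecture and some related decision procedures. \emph{Internat. J. Algebra Comput.}, 1:127--146, 1991.

\bibitem{BIS90} D.~A.~M. Barrington, N.~Immerman, and H.~Straubing. On uniformity within $\mathrm{NC}^1$. \emph{J. Comput. System Sci.}, 41:274--306, 1990.

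\bibitem{Cou90} B.~Courcelle. The monadic second-order logic of graphs. I. Recognizable sets of finite graphs. \emph{Inform. and Comput.}, 85:12--75, 1990.

\bibitem{vGS19} S.~J. van Gool and B.~Steinberg. Pointlike sets for varieties determined by groups. \emph{Adv. Math.}, 348, 2019. arXiv:1801.04638.

\bibitem{Hen88} K.~Henckell. Pointlike sets: the finest aperiodic cover of a finite semigroup. \emph{J. Pure Appl. Algebra}, 55:85--126, 1988.

\bibitem{HRS10} K.~Henckell, J.~Rhodes, and B.~Steinberg. Aperiodic pointlikes and beyond. \emph{Internat. J. Algebra Comput.}, 20:287--305, 2010.

\bibitem{KR68} K.~Krohn and J.~Rhodes. Complexity of finite semigroups. \emph{Ann. of Math.}, 88:128--160, 1968.

\bibitem{MRS24} S.~Margolis, J.~Rhodes, and A.~Schilling. Decidability of Krohn--Rhodes complexity for all finite semigroups and automata. arXiv:2406.18477, 2024.

\bibitem{MP71} R.~McNaughton and S.~Papert. \emph{Counter-Free Automata}. MIT Press, 1971.

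\bibitem{PZ16} T.~Place and M.~Zeitoun. Separating regular languages with first-order logic. \emph{Log. Methods Comput. Sci.}, 12(1:5), 2016.

\bibitem{PZsf} T.~Place and M.~Zeitoun. Closing star-free closure. arXiv:2307.09376, 2023.

\bibitem{PZgr} T.~Place and M.~Zeitoun. Group separation strikes back. In \emph{LICS}, 2023. arXiv:2205.01632.

\bibitem{RS09} J.~Rhodes and B.~Steinberg. \emph{The q-theory of Finite Semigroups}. Springer, 2009.

\bibitem{RT89} J.~Rhodes and B.~Tilson. The kernel of monoid morphisms. \emph{J. Pure Appl. Algebra}, 62:227--268, 1989.

\bibitem{Sch65} M.~P. Sch\"utzenberger. On finite monoids having only trivial subgroups. \emph{Information and Control}, 8:190--194, 1965.

\bibitem{Sim90} I.~Simon. Factorization forests of finite height. \emph{Theoret. Comput. Sci.}, 72:65--94, 1990.

\bibitem{Sim94} I.~Simon. On semigroups of matrices over the tropical semiring. \emph{RAIRO Inform. Th\'eor. Appl.}, 28:277--294, 1994.

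\bibitem{Str94} H.~Straubing. \emph{Finite Automata, Formal Logic, and Circuit Complexity}. Birkh\"auser, 1994.

\bibitem{STT95} H.~Straubing, D.~Th\'erien, and W.~Thomas. Regular languages defined with generalized quantifiers. \emph{Inform. and Comput.}, 118:289--301, 1995.

\bibitem{Wil99} T.~Wilke. Classifying discrete temporal properties. In \emph{STACS}, pages 32--46, 1999.

\end{thebibliography}

\end{document}
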